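\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\F{{\mathbb F}}\def\G{{\mathbb G}}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\V{{\mathbb V}}
\def\PP{{\mathbb P}}\def\O{{\mathscr O}}\def\K{{\mathrm K}}
\def\sS{{\mathscr S}}\def\sA{{\mathscr A}}\def\sB{{\mathscr B}}\def\Y{{\mathscr Y}}
\def\Fb{{\overline{\F}_q}}\def\ur{{\mathrm{ur}}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sh}{Sh}
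\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Recurrence of Hecke orbits and the Tate conjecture]
{$p$-adic recurrence of Hecke orbits and its applications to the Tate conjecture for hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective variety over a finite field which lifts to a hyper-K\"ahler variety of $K3^{[n]}$-type. We show that any lifting of $Y$ is isogenous to many other liftings of $Y$, and deduce that the Tate endomorphisms of the transcendental part of $H^2(Y)$ are algebraic. Consequently, the Tate conjecture holds in codimension $2$ on all powers of $Y$ as soon as it holds for divisors, and we prove the latter when the geometric Picard number is at least $2$. For fourfolds this covers every codimension. There is no condition on the characteristic, on the ramification of the lifting, or on the deformations of $Y$. We also prove the Tate conjecture for the square of a cubic fourfold over a finite field of odd characteristic.
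\end{abstract}

\maketitle

\section{Introduction}

Ito, Ito and Koshikawa proved the Tate conjecture for the square of a $K3$ surface over a finite field \cite{IIK}. They lift the surface to characteristic $0$ together with the action of a torus, and then use the algebraicity of rational Hodge isometries. Their CM liftings come from integral canonical models, integral $p$-adic Hodge theory, and the \'etaleness of the period map in mixed characteristic. This \'etaleness is not available for an arbitrary reduction of a hyper-K\"ahler variety of higher dimension.

In this paper we replace CM liftings by a compactness argument, which needs the period map only in characteristic $0$. We obtain the following results over finite fields:
\begin{enumerate}
\item (see Theorem \ref{A}) For every variety $Y$ of $K3^{[n]}$-type, the Tate endomorphisms of the transcendental part of $H^2(Y)$ are algebraic.
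\item (see Theorem \ref{B}) The Tate conjecture for divisors on $Y$ implies the Tate conjecture in codimension $2$ for all powers of $Y$. Both hold if the geometric Picard number is at least $2$.
\item (see Theorem \ref{C}) The Tate conjecture holds in every codimension for the square of a cubic fourfold in odd characteristic, and for its variety of lines.
\end{enumerate}
All of them follow from a recurrence theorem for liftings; see Theorem \ref{D}.

\subsection{The Tate conjecture for varieties of $K3^{[n]}$-type}

Let $q$ be a power of a prime $p$, and let $W$ be a smooth projective variety over $\F_q$. We say that the \emph{Tate conjecture holds for $W$ in codimension $j$} if the classes of cycles of codimension $j$ span the $\Q_\ell$-vector space
$H^{2j}(W_{\Fb},\Q_\ell(j))^{\Frob_q=1}$
for every $\ell\neq p$, and span the $\Q_p$-vector space of classes in $H^{2j}_{\mathrm{cris}}(W)[1/p]$ on which the absolute Frobenius acts as $p^j$.

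Let $n\ge1$. A smooth projective variety $Y$ over $\F_q$ is \emph{of $K3^{[n]}$-type} if, after a finite extension of $\F_q$, it is the special fiber of a smooth projective scheme $\Y$ over $\O_K$ with the following property. Here $K$ is a finite extension of $\Q_p$, and we require that, for some embedding $K\hookrightarrow\C$, the variety $\Y_\C$ is deformation equivalent to the Hilbert scheme of $n$ points on a $K3$ surface.

The \emph{transcendental part} $T_\ell(Y)\subset H^2(Y_\Fb,\Q_\ell(1))$ is the largest $\Frob_q$-stable subspace on which no eigenvalue is a root of unity.

\begin{thm}[see Theorem \ref{End}]\label{A}
Let $Y$ be of $K3^{[n]}$-type over $\F_q$. For every $\ell\neq p$, the action of $\Frob_q$ on $T_\ell(Y)$ is semisimple, and every endomorphism of $T_\ell(Y)$ commuting with it is a linear combination of algebraic correspondences. The same holds in crystalline cohomology.
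\end{thm}

Replace $\Frob_q$ by a power whose eigenvalues on $T_\ell(Y)$ generate a torsion-free group, and list the distinct eigenvalues as $\alpha_1^{\pm1},\dots,\alpha_s^{\pm1}$. We call $Y$ \emph{neat} if $\alpha_1,\dots,\alpha_s$ are multiplicatively independent. Their multiplicities are arbitrary. For example, $Y$ is neat if $H^2(Y)$ is ordinary; see Remark \ref{ordinary}.

\begin{thm}[see Section \ref{proofB}]\label{B}
Let $Y$ be of $K3^{[n]}$-type over $\F_q$. Consider the condition
\begin{enumerate}
\item[(D)] the Tate conjecture for divisors holds for $Y$ over every finite extension of $\F_q$.
\end{enumerate}
Then the following assertions hold.
\begin{enumerate}
\item If the Picard number of $Y_\Fb$ is at least $2$, then (D) holds.
\item If (D) holds, then for every $m\ge1$ the Tate conjecture holds for cycles of codimension at most $2$ and of dimension at most $2$ on $Y^m$. In particular, if $n=2$, it holds for $Y$ in every codimension.
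\item If (D) holds and $Y$ is neat, then the Tate conjecture holds for every $Y^m$ in every codimension.
\end{enumerate}
\end{thm}

In these cases numerical and homological equivalence also agree; see Lemma \ref{change}.

\begin{rem}
The following cases were known.
\begin{enumerate}
\item For $K3$ surfaces, (D) is proved in \cite{Charles,KimMP,MP,Maulik}, and Theorem \ref{A} is the main result on cycles in \cite{IIK}. We do not use these theorems, and we obtain short proofs of them; see Remark \ref{K3}.
\item For $n\geq2$, Charles proved (D) when the lifting is unramified, $p>2n$, and $p$ divides neither the degree of the polarization nor the discriminant of the primitive lattice \cite{Charles}.
\item If the eigenvalues on $T_\ell(Y)$ are simple, Theorem \ref{A} follows by taking powers of Frobenius. Zarhin used this to treat all powers of ordinary $K3$ surfaces and of ordinary cubic fourfolds \cite{ZarhinK3,ZarhinCubic}.
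\item Supersingular varieties of the known types are studied in \cite{FHL}.
\end{enumerate}
For $n\ge2$, one cannot in general reduce to a $K3$ surface: the bound for $\dim T_\ell(Y)$ is $22$, while for $K3$ surfaces it is $20$.
\end{rem}

\subsection{The Tate conjecture for the squares of cubic fourfolds}

For a cubic fourfold, we define the transcendental part and neatness using $H^4(X_\Fb,\Q_\ell(2))$.

\begin{thm}[see Section \ref{proofC}]\label{C}
Let $X$ be a smooth cubic fourfold over $\F_q$ with hyperplane class $h$. Assume that $p$ is odd, or that $X_\Fb$ contains a surface which is not numerically proportional to $h^2$. Then the Tate conjecture holds in every codimension for $X\times X$ and for the variety of lines on $X$. If $X$ is neat, it holds for all powers of $X$.
\end{thm}

\subsection{Isogenous liftings with the same special fiber}

The next theorem applies to hyper-K\"ahler varieties of any deformation type with $b_2\geq4$, for which $i=1$, and to cubic fourfolds, for which $i=2$. We write $P^{2i}$ for primitive cohomology.

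\begin{thm}[see Theorem \ref{lift}]\label{D}
Let $\Y$ be a polarized smooth projective scheme over $\O_K$ with special fiber $Y$, such that $\Y_\C$ is one of these varieties. After a finite extension of $K$, there exist a prime $\ell\ne p$ and a Zariski dense subgroup $\Gamma$ of the centralizer of Frobenius in
$\SO(P^{2i}(Y_\Fb,\Q_\ell(i)))$
with the following property. For every $\gamma\in\Gamma$, there are a second lifting $\Y_\gamma$ of $Y$ over $\O_K$ and a rational Hodge isometry
\[
P^{2i}(\Y_{\gamma,\C},\Q(i))\cong P^{2i}(\Y_\C,\Q(i))
\]
whose specialization is $\gamma$.
\end{thm}

\begin{rem}
Our finiteness argument is that of Tate \cite{Tate66}, in the form given to it by Kisin \cite[\S2.1]{Kisin17}. Like Kisin, Madapusi Pera and Shin \cite{KMS}, we run it on a model defined by normalization. The difference is that we apply it to points over $\O_K/\varpi^N$ for large $N$, and use it to produce liftings. The idea of lifting an isogeny of $K3$ surfaces to an isogeny between suitable liftings of its source and target appears in Yang's work \cite{Yang}, where the liftings come from deformation theory.
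\end{rem}

\subsection{Remarks on the remaining cases}

We do not prove (D) when the geometric Picard number is $1$. We also do not prove the Tate conjecture for all powers of a variety which is not neat, or for products of unrelated varieties. By the Tate conjecture for abelian varieties over finite fields \cite{OpenAI}, these statements would follow from the algebraicity of the Kuga--Satake correspondence. The companion preprints of \cite{OpenAI} which claimed this algebraicity for $K3$ surfaces were withdrawn on 7 October 2026. We use neither \cite{OpenAI} nor its companions.

\subsection{Outline of the proofs of the main theorems}

The liftings of $Y$ form a $p$-adic open set in a parameter space. By the local Torelli theorem in characteristic $0$, their periods fill a neighborhood of the period $x$ of $\Y$ in the set of $K$-points of a Shimura variety. We have no control on the size of this neighborhood.

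Let $Z(\Q_\ell)$ be the centralizer of Frobenius. The Hecke translates of $x$ under $Z(\Q_\ell)$ are integral points over the same field $K$. Hence they fall into finitely many classes modulo $\varpi^N$, and the stabilizer of $x$ modulo $\varpi^N$ is a cocompact lattice in $Z(\Q_\ell)$. For a suitable $\ell$ this lattice is Zariski dense. For large $N$ it moves $x$ within the given neighborhood. This proves Theorem \ref{D}.

The resulting isometries are algebraic by theorems of Buskin and Markman, and specializing them gives Theorem \ref{A}. They also move one primitive divisor class to a spanning set of primitive Tate classes, which gives Theorem \ref{B} (1). For the other assertions, we express the cohomology of $Y$ in terms of $H^2(Y)$ by algebraic correspondences.

\subsection{Outline of this paper}

Section \ref{S2} recalls the Shimura varieties and their normal models. Section \ref{S3} proves recurrence on these models, and Section \ref{S4} constructs the liftings. Section \ref{S5} treats endomorphisms and divisors. Section \ref{S6} treats powers.

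\subsection{Notation}

For a finite extension $K$ of $\Q_p$, we write $\O_K$ for its ring of integers, $\varpi$ for a uniformizer, $\F_q$ for the residue field, and $\O^\ur$ for the ring of integers of the maximal unramified extension $K^\ur\subset\overline K$.

We fix an isomorphism of fields $\overline K\cong\C$. It can be chosen to agree with a given embedding $K\hookrightarrow\C$ on a finitely generated field of definition of $\Y_K$. Every complex variety, and every morphism of complex varieties, is then defined over a finite extension of $K$.

A class or a map in the $\ell$-adic cohomology of varieties over $\Fb$ is called \emph{algebraic} if it is a $\Q_\ell$-linear combination of those given by algebraic cycles.

\section{Shimura varieties}\label{S2}

\subsection{Shimura varieties over $\Q$}\label{ShQ}

Let $V$ be a quadratic space over $\Q$ of signature $(r-2,2)$, with $r\geq3$. Put $G=\GSpin(V)$. It is a central extension of $\SO(V)$ by $\G_m$. Let $D$ be the space of oriented negative planes in $V_\R$. The Shimura datum $(G,D)$ has reflex field $\Q$. It embeds in the Siegel datum of a symplectic form $\psi$ on the Clifford algebra $C$ of $V$, on which $\G_m$ acts by scalars; see \cite[\S3]{MPspin}.

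Fix a prime $\ell\ne p$, a lattice in $C$ on which $\psi$ is integral, and an integer $m_0\ge3$ prime to $p\ell$. Let $\K'=\K'_\ell\K'^{\ell}\subset\GSp(C)(\A_f)$ be the principal congruence subgroup of level $m_0$ for this lattice. Choose a neat compact open subgroup $\K=\K_\ell\K^\ell$ of $G(\A_f)$ contained in $\K'$.

For a compact open subgroup $U\subset G(\Q_\ell)$, let $\Sh_U$ be the canonical model over $\Q$ of level $U\K^\ell$. Put $\Sh=\Sh_{\K_\ell}$ and $\Sh_\infty=\varprojlim_U\Sh_U$. The group $G(\Q_\ell)$ acts on $\Sh_\infty$ on the right, and $\Sh_\infty\to\Sh$ is a $\K_\ell$-torsor.

The representation $V$ defines a variation of Hodge structure $\V_B$ on $\Sh(\C)$, and a lisse sheaf $\V_\ell=\Sh_\infty\times^{\K_\ell}V_{\Q_\ell}$ on $\Sh$. A point $\tilde x\in\Sh_\infty(\C)$ above $x$ gives an isometry $\eta_{\tilde x}\colon V_{\Q_\ell}\cong\V_{\ell,x}$. For $g\in G(\Q_\ell)$, we denote the image of $\tilde xg$ in $\Sh$ by $x_g$.

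\begin{lem}\label{isogeny}
There is a rational Hodge isometry $f_g\colon\V_{B,x_g}\cong\V_{B,x}$ such that
$f_g\circ\eta_{\tilde xg}=\eta_{\tilde x}\circ g$.
\end{lem}

\begin{proof}
Represent $\tilde x$ by $(z,a)\in D\times G(\A_f)$, and $\tilde xg$ by $(z,ag)$. These choices identify both Betti fibers with $V$, endowed with the Hodge structure $z$. They identify $\eta_{\tilde x}$ with $a_\ell$, and $\eta_{\tilde xg}$ with $a_\ell g$. Take $f_g$ to be the identity of $V$.
\end{proof}

\subsection{Normal integral models}

For a compact open subgroup $U'\subset\GSp(C)(\Q_\ell)$, let $\sA_{U'}$ be the Siegel moduli scheme over $\Z_{(p)}$ of level $U'\K'^\ell$; see \cite[(2.3.3)]{Kisin10}. It classifies polarized abelian schemes with a level structure away from $p$. The degree of the polarization may be divisible by $p$. These schemes are quasi-projective, the transition maps are finite \'etale, and $\GSp(C)(\Q_\ell)$ acts on the tower.

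For $U\subset U'$, the morphism $\Sh_U\to\sA_{U',\Q}$ is finite; see \cite[\S1.3]{KMS}. Let $\sS_U$ be the normalization of $\sA_{U'}$ in $\Sh_U$. It is finite over $\sA_{U'}$, has generic fiber $\Sh_U$, and is independent of $U'$. Put $\sS=\sS_{\K_\ell}$ and $\sS_\infty=\varprojlim_U\sS_U$.

\begin{lem}\label{tower}
The action of $G(\Q_\ell)$ extends to $\sS_\infty$, and $\sS_\infty\to\sS$ is a pro-\'etale $\K_\ell$-torsor. In particular, $\V_\ell$ extends to $\sS$.
\end{lem}

\begin{proof}
The action extends because normalization is functorial. Let $U'$ be an open normal subgroup of $\K'_\ell$, and put $U=U'\cap\K_\ell$. The map
$\Sh_U\to\Sh\times_{\sA_{\K'_\ell}}\sA_{U'}$
is a map of torsors over $\Sh$, equivariant for the injection $\K_\ell/U\to\K'_\ell/U'$. It is therefore an open and closed immersion. Hence $\sS_U$ is a union of connected components of the normal scheme $\sS\times_{\sA_{\K'_\ell}}\sA_{U'}$, and it is finite \'etale over $\sS$. It is a $\K_\ell/U$-torsor, since this holds on the generic fiber. Such subgroups $U$ are cofinal.
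\end{proof}

\begin{lem}\label{good}
Let $x\in\Sh(K)$, and assume that the Galois representation $\V_{\ell,x}$ is unramified. After a finite extension of $K$, the point $x$ extends to $\sS(\O_K)$, and Frobenius acts semisimply on $\V_{\ell,x}$.
\end{lem}

\begin{proof}
The fiber of $\Sh_\infty$ over $x$ gives a homomorphism $\Gal(\overline K/K)\to G(\Q_\ell)$. Its action on $C_{\Q_\ell}$ is the Tate module of the abelian variety $A_x$ attached to $x$. By assumption, inertia acts by scalars. It is quasi-unipotent, so it acts trivially after a finite extension of $K$.

By the N\'eron--Ogg--Shafarevich criterion, $A_x$ then has good reduction. Its polarization and level structure extend, giving a point of $\sA_{\K'_\ell}(\O_K)$. Since $\sS$ is finite over $\sA_{\K'_\ell}$, the point $x$ extends as well. The Frobenius of an abelian variety over a finite field is semisimple, and $C$ is a faithful representation of $G$. This gives the last assertion.
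\end{proof}

\section{Recurrence of Hecke orbits}\label{S3}

Let $x\in\sS(\O_K)$, and choose $\tilde x\in\sS_\infty(\O^\ur)$ above it. Let $\sigma\in\Gal(K^\ur/K)$ be the arithmetic Frobenius. Define $\varphi\in\K_\ell$ by
\[
\sigma(\tilde x)=\tilde x\varphi .
\]
Let $Z\subset G_{\Q_\ell}$ be the centralizer of $\varphi$. In this section we assume:
\begin{enumerate}
\item[($*$)] $G_{\Q_\ell}$ is split, $\varphi$ is diagonalizable on $V_{\Q_\ell}$ over $\Q_\ell$, and $-1$ is not an eigenvalue.
\end{enumerate}

\subsection{The centralizer of Frobenius}

Write the eigenspace decomposition as
\[
V_{\Q_\ell}=V_1\oplus\bigoplus_{\nu=1}^s(V_{\alpha_\nu}\oplus V_{\alpha_\nu^{-1}}).
\]
The centralizer of the image of $\varphi$ in $\SO(V_{\Q_\ell})$ is the Levi subgroup
\[
\overline Z=\SO(V_1)\times\prod_{\nu=1}^s\GL(V_{\alpha_\nu}).
\]

\begin{lem}\label{Levi}
The group $Z$ is the inverse image of $\overline Z$. In particular, it is connected, reductive and split.
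\end{lem}

\begin{proof}
The inverse image $Z'$ is a Levi subgroup of the split group $G_{\Q_\ell}$, and it contains $Z$. Let $S\subset\overline Z$ be the product of the centers of the groups $\GL(V_{\alpha_\nu})$. Its inverse image is a normal torus in the connected group $Z'$, hence it is central. It contains $\varphi$. Thus $Z'\subset Z$.
\end{proof}

\subsection{Stabilizers of points modulo $\varpi^N$}

For $N\ge1$, let $\Gamma_N\subset Z(\Q_\ell)$ be the stabilizer of the image of $\tilde x$ in $\sS_\infty(\O^\ur/\varpi^N)$.

\begin{prop}\label{recurrence}
\begin{enumerate}
\item For every $g\in Z(\Q_\ell)$, we have $x_g\in\sS(\O_K)$. If $g\in\Gamma_N$, then $x_g\equiv x \pmod{\varpi^N}$.
\item The subgroup $\Gamma_N$ is discrete and cocompact in $Z(\Q_\ell)$.
\item The subgroup $\Gamma_N$ is Zariski dense in $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The Hecke action commutes with the Galois action, so
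\begin{equation}\label{Frobenius}
\sigma(\tilde xg)=\tilde x\varphi g=(\tilde xg)\varphi .
\end{equation}
Since $\varphi\in\K_\ell$, the point $x_g\in\sS(\O^\ur)$ is fixed by $\sigma$. Hence it is defined over $\O_K$. The second assertion follows from the definition of $\Gamma_N$.

(2) The group $\K_\ell$ acts freely on $\sS_\infty(\O^\ur/\varpi^N)$ by Lemma \ref{tower}. Thus $\Gamma_N\cap\K_\ell=1$, and $\Gamma_N$ is discrete.

The set $\sS(\O_K/\varpi^N)$ is finite. By (1), there are $g_1,\dots,g_t\in Z(\Q_\ell)$ such that, for each $g\in Z(\Q_\ell)$, we have $x_g\equiv x_{g_j}$ modulo $\varpi^N$ for some $j$. As $\O^\ur/\varpi^N$ is a local ring, there is then an element $k\in\K_\ell$ with
\[
\tilde xg\equiv\tilde xg_jk\pmod{\varpi^N}.
\]
Applying $\sigma$ and using \eqref{Frobenius}, we find $\tilde xg_jk\varphi\equiv\tilde xg_j\varphi k$. By freeness, $k$ commutes with $\varphi$. Hence $gk^{-1}g_j^{-1}\in\Gamma_N$. We have shown that
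\[
Z(\Q_\ell)=\bigcup_{j=1}^t\Gamma_N\,g_j\,(\K_\ell\cap Z(\Q_\ell)).
\]

(3) Let $Q\subset Z$ be the Zariski closure of $\Gamma_N$. By (2), the quotient $Q(\Q_\ell)\backslash Z(\Q_\ell)$ is compact. By \cite[Proposition 9.3]{BT}, an algebraic subgroup with this property contains a maximal connected split solvable subgroup. Since $Z$ is split, $Q$ contains a Borel subgroup, so it is parabolic.

The closed subgroup $Q(\Q_\ell)$ contains $\Gamma_N$ as a discrete cocompact subgroup, and is therefore unimodular. The group of points of a proper parabolic subgroup is not unimodular. Hence $Q=Z$.
\end{proof}

\section{Construction of isogenous liftings}\label{S4}

\subsection{Varieties with full periods}

\begin{defn}\label{full}
Let $X\subset\PP^M_\C$ be smooth and connected of dimension $d\ge2i$. We say that $X$ has \emph{full periods of $K3$ type} in degree $2i$ if:
\begin{enumerate}
\item the nonzero Hodge numbers of $P^{2i}(X,\Q(i))$ are $h^{1,-1}=h^{-1,1}=1$ and $h^{0,0}=r-2\geq1$;
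\item $X$ is the fiber over a point $b$ of a family of smooth subvarieties of $\PP^M_\C$ over a smooth connected variety $B$, whose period map for $P^{2i}$ is a submersion at $b$.
\end{enumerate}
\end{defn}

We equip $P^{2i}$ with the form $(u,v)\mapsto\pm\int uvh^{d-2i}$, where $h$ is the hyperplane class. The sign is chosen so that the signature is $(r-2,2)$.

\begin{ex}\label{examples}
A projective hyper-K\"ahler variety $X$ with $b_2\ge4$, embedded by a complete linear system $|L|$, has full periods in degree $2$. Indeed, the deformation space of $(X,L)$ is smooth and maps isomorphically onto an open set of the period domain \cite{Beauville}. Since $H^1(X,L)=0$, the Hilbert scheme is smooth over this deformation space. A smooth cubic fourfold has full periods in degree $4$, by the infinitesimal Torelli theorem and the equality of its number of moduli with $r-2=20$.
\end{ex}

\subsection{The lifting theorem}

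\begin{thm}\label{lift}
Let $\Y\subset\PP^M_{\O_K}$ be a closed subscheme, smooth over $\O_K$, with special fiber $Y$. Assume that $\Y_\C$ has full periods of $K3$ type in degree $2i$. After a finite extension of $K$, there is a prime $\ell\ne p$ such that $P_\ell=P^{2i}(Y_\Fb,\Q_\ell(i))$ has the following properties.
\begin{enumerate}
\item $\Frob_q$ is diagonalizable on $P_\ell$, and its eigenvalues generate a torsion-free group.
\item The centralizer of $\Frob_q$ in $\SO(P_\ell)$ contains a Zariski dense subgroup $\Gamma$ with the following property. For every $\gamma\in\Gamma$, there exist a smooth closed subscheme $\Y_\gamma\subset\PP^M_{\O_K}$ with special fiber $Y$, such that $\Y_{\gamma,\C}$ is a member of the family in Definition \ref{full}, and a rational Hodge isometry
\[
f_\gamma\colon P^{2i}(\Y_{\gamma,\C},\Q(i))\cong P^{2i}(\Y_\C,\Q(i)).
\]
When the $\ell$-adic realizations of both sides are identified with $P_\ell$ by specialization, $f_\gamma$ becomes $\gamma$.
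\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the choice of $\ell$.}
Put $V=P^{2i}(\Y_\C,\Q(i))$. The characteristic polynomial of $\Frob_q$ on $P_\ell$ has rational coefficients and is independent of $\ell$. Enlarge $K$ so that its roots generate a torsion-free group. By the Chebotarev density theorem, we can choose $\ell\neq p$ such that both this polynomial and $G=\GSpin(V)$ split over $\Q_\ell$. These properties persist under further extensions of $K$. We use the notation of Section \ref{S2} for this $V$ and this $\ell$.

\emph{Step 2: the period map over $K$.}
This step follows Deligne \cite{DeligneK3}. Let $(B,b)$ be as in Definition \ref{full}, and let $\mathcal P$ be the local system of primitive cohomology, twisted by $i$. Its monodromy preserves a lattice in $V$. The stabilizer of a component of $D$ in $G(\Q)\cap\K$ maps isomorphically onto an arithmetic subgroup of $\SO(V)$. After replacing $B$ by a connected finite \'etale cover, we may assume that the monodromy lies in this subgroup. We obtain a period map
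\[
\rho\colon B\to\Sh_\C
\]
and an isometry of variations of Hodge structure $\mathcal P_B\cong\rho^*\V_B$. The map $\rho$ is algebraic by Borel's theorem \cite{Borel}, and it is smooth at $b$. Shrink $B$ so that it is affine. Since $\overline K\cong\C$, we may enlarge $K$ so that $B$, $b$, the family and $\rho$ are defined over $K$. The fiber over $b$ is then $\Y_K$.

As $\rho$ dominates a component of $\Sh_\C$, the geometric monodromy group has finite index in an arithmetic subgroup of $\SO(V)$. It therefore acts absolutely irreducibly on $V$. By Schur's lemma, $\Gal(\overline K/K)$ acts on the isometry $\mathcal P_\ell\cong\rho^*\V_\ell$ over $B_{\overline K}$ through a character. This character takes values in $\{\pm1\}$, because both forms are Galois invariant. After a further extension of $K$, we thus have an isometry of lisse sheaves over $B$:
\begin{equation}\label{sheaves}
\mathcal P_\ell\cong\rho^*\V_\ell .
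\end{equation}

Put $x=\rho(b)$. By \eqref{sheaves}, the representation $\V_{\ell,x}$ is unramified. By Lemma \ref{good}, we may assume that $x\in\sS(\O_K)$ and that Frobenius is semisimple. This proves (1), and the condition ($*$) of Section \ref{S3}. From now on $K$ is fixed.

\emph{Step 3: an integral model of the family.}
Choose an affine $\O_K$-model $\sB_0$ of $B$, of finite type, such that $b$ extends to a section. Let $\mathscr H$ be the open subscheme of the Hilbert scheme of $\PP^M_{\O_K}$ parametrizing smooth subschemes with the Hilbert polynomial of $Y$. Let $\sB$ be the normalization of the closure of $B$ in
\[
\sB_0\times_{\O_K}\mathscr H\times_{\O_K}\sS_{\O_K}.
\]
It is normal, connected and of finite type over $\O_K$, with generic fiber $B$. The point $b$ extends to an $\O_K$-point of each of the three factors, hence of $\sB$.

By construction, the smooth family and the map $\rho$ extend over $\sB$. Thus both sides of \eqref{sheaves} extend to lisse sheaves on $\sB$. Since $\sB$ is normal, the map $\pi_1(B)\to\pi_1(\sB)$ is surjective, so the isometry \eqref{sheaves} extends too.

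Let $\Omega\subset\sB(\O_K)$ be the set of sections which agree with $b$ modulo $\varpi$. It is open in $B(K)$, and each of its points gives a lifting of $Y$. Since $\rho$ is smooth at $b$, the implicit function theorem shows that $\rho(\Omega)$ is a neighborhood of $x$ in $\Sh(K)$. Hence there is an $N\geq1$ such that
\begin{equation}\label{ball}
\{\,y\in\sS(\O_K)\mid y\equiv x \bmod \varpi^N\,\}\subset\rho(\Omega).
\end{equation}

\emph{Step 4: recurrence.}
Choose $\tilde x\in\sS_\infty(\O^\ur)$ above $x$. Its reduction modulo $\varpi$ and \eqref{sheaves} identify $V_{\Q_\ell}$ with $P_\ell$, and the action of $\varphi$ with that of $\Frob_q^{-1}$. Let $\Gamma$ be the image of $\Gamma_N$ in $\SO(P_\ell)$. By Lemma \ref{Levi} and Proposition \ref{recurrence} (3), it is Zariski dense in the centralizer of $\Frob_q$.

Let $g\in\Gamma_N$, with image $\gamma\in\Gamma$. By Proposition \ref{recurrence} (1) and \eqref{ball}, we have $x_g=\rho(b')$ for some $b'\in\Omega$. Let $\Y_\gamma$ be the pullback of the family along $b'$. Lemma \ref{isogeny} gives a rational Hodge isometry $f_\gamma$ with
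\[
f_\gamma\circ\eta_{\tilde xg}=\eta_{\tilde x}\circ g .
\]
The points $\tilde x$ and $\tilde xg$ trivialize $\mathcal P_\ell$ along the sections $b$ and $b'$ over $\O^\ur$. These points have the same reduction modulo $\varpi$. So the two trivializations agree at the common geometric closed point of $b$ and $b'$. In other words, $\eta_{\tilde x}$ and $\eta_{\tilde xg}$ specialize to the same isomorphism $V_{\Q_\ell}\cong P_\ell$. It follows that $f_\gamma$ specializes to $\gamma$.
\end{proof}

\section{Endomorphisms and divisors}\label{S5}

\subsection{Change of the cohomology theory}

The following lemma is standard; compare \cite[\S2]{Tate94}.

\begin{lem}\label{change}
Let $W$ be smooth projective of dimension $d$ over $\F_q$, and let $2j\le d$. Assume that, for one prime $\ell\neq p$, the part of $H^{2j}(W_\Fb,\Q_\ell(j))$ on which the eigenvalues of $\Frob_q$ are roots of unity is algebraic. Then the Tate conjecture holds for $W$ in codimensions $j$ and $d-j$ over every finite extension of $\F_q$. In these codimensions, numerical and homological equivalence agree for cycles with rational coefficients.
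\end{lem}

\begin{proof}
The dimension $\mu$ of this part is the same for all $\ell$ and for crystalline cohomology \cite{KM}. By the hard Lefschetz theorem, the assumption also holds for $d-j$. By Poincar\'e duality, there are $\mu$ cycles of codimension $j$ and $\mu$ cycles of codimension $d-j$ whose intersection matrix is invertible. Their classes are linearly independent in every theory. Thus they span the parts in question, which are dual to each other.

This proves the assertions over every sufficiently large finite field. They descend to subfields by taking traces. In the crystalline case, we pass from the linear Frobenius to the absolute Frobenius by Hilbert's theorem 90.
\end{proof}

\subsection{The results of Buskin and Markman}

\begin{thm}[Buskin \cite{Buskin} for $n=1$, Markman \cite{MarkmanIsom} for $n\ge2$]\label{BM}
Let $X$ and $X'$ be complex projective varieties of $K3^{[n]}$-type. Every Hodge isomorphism $H^2(X',\Q)\cong H^2(X,\Q)$ preserving the Beauville--Bogomolov forms is induced by an algebraic cycle on $X'\times X$ with rational coefficients.
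\end{thm}

For the rest of the paper, $Y$ is either a variety of $K3^{[n]}$-type, with $i=1$, or a smooth cubic fourfold, with $i=2$. A smooth cubic fourfold can be lifted by lifting its equation. By Example \ref{examples}, Theorem \ref{lift} applies in both cases. We enlarge $\F_q$, and fix $\ell$ and $\Gamma$, as in that theorem. We write
\[
H=H^{2i}(Y_\Fb,\Q_\ell(i))=\Q_\ell h^i\oplus V_1\oplus T,
\qquad T=\bigoplus_{\alpha\ne1}V_\alpha ,
\]
where the $V_\alpha$ are the eigenspaces of $\Frob_q$ on $P_\ell$. Thus $T$ is the transcendental part. Further extensions of $\F_q$ change neither these spaces nor the Frobenius invariants in the tensor powers of $H$.

\begin{prop}\label{algebraic}
Every $\gamma\in\Gamma$ is the restriction to $P_\ell$ of an algebraic self-correspondence of $Y_\Fb$ with rational coefficients.
\end{prop}

\begin{proof}
Specialization of cycles is compatible with cycle classes, and the special fiber of $\Y_\gamma\times\Y$ is $Y\times Y$. So it suffices to show that $f_\gamma$ is algebraic.

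Suppose that $Y$ is of $K3^{[n]}$-type. By the Fujiki relation, our form on $P^2$ is a multiple of the Beauville--Bogomolov form. The multiplier and the Beauville--Bogomolov square of $h$ are constant in the family. Hence $f_\gamma$ extends by $h\mapsto h$ to an isometry as in Theorem \ref{BM}.

Suppose that $Y$ is a cubic fourfold. For a complex cubic fourfold $X$, the variety of lines $F(X)$ is of $K3^{[2]}$-type. The incidence correspondence gives an isomorphism
\[
a\colon H^4(X,\Q(2))\cong H^2(F(X),\Q(1)).
\]
It identifies the primitive parts, and multiplies the forms on them by a nonzero constant independent of $X$; see \cite{BD}. On the primitive parts, $a^{-1}$ is therefore a multiple of the adjoint of $a$. This adjoint is algebraic: up to sign, it is multiplication by the square of the Pl\"ucker class followed by the transposed correspondence. Thus the assertion follows from Theorem \ref{BM} for the varieties of lines.
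\end{proof}

\subsection{Endomorphisms of the transcendental part}

\begin{thm}\label{End}
Let $Y$ be a variety of $K3^{[n]}$-type or a smooth cubic fourfold over a finite field. In $\ell'$-adic cohomology for every $\ell'\ne p$, and in crystalline cohomology, Frobenius is semisimple on the transcendental part, and its commutant is spanned by algebraic correspondences.
\end{thm}

\begin{proof}
By taking traces, it is enough to prove this after a finite extension of the ground field. By \cite{KM}, some polynomial $\pi$ in the graph of Frobenius, with rational coefficients, induces the projector onto the transcendental part in every theory.

Consider first the chosen prime $\ell$. The $V_\alpha$ with $\alpha\neq1$ are absolutely irreducible representations of $\overline Z$. They are pairwise non-isomorphic, since the central element $\Frob_q$ acts on them by different scalars. Hence the image of $\overline Z$ spans
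\[
\End_{\Frob_q}(T)=\prod_{\alpha\ne1}\End(V_\alpha).
\]
By Zariski density, so does the image of $\Gamma$. Put $\mu=\sum_{\alpha\neq1}(\dim V_\alpha)^2$. By Proposition \ref{algebraic}, there are correspondences $z_1,\dots,z_\mu$ with rational coefficients such that the $\pi z_a\pi$ form a basis of this algebra. We may assume they are defined over $\F_q$.

The trace form of a product of matrix algebras is non-degenerate. Thus the matrix with entries $\operatorname{tr}(\pi z_a\pi z_b)$ is invertible. Its entries are intersection numbers, so they do not depend on the cohomology theory. Hence the $\pi z_a\pi$ are linearly independent in every theory, and they commute with Frobenius. For an operator with the given characteristic polynomial, the commutant has dimension at most $\mu$, with equality only if the operator is semisimple. Both assertions follow.
\end{proof}

\subsection{The invariant part}

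\begin{prop}\label{invariant}
Assume that there are two algebraic classes in $P_\ell$ with nonzero pairing. Then every class in $V_1$ is algebraic.
\end{prop}

\begin{proof}
Let $V_{\mathrm{alg}}\subset V_1$ be the subspace of algebraic classes. It is stable under $\Gamma$ by Proposition \ref{algebraic}, hence under $\SO(V_1)$ by Zariski density. If $\dim V_1\neq2$, this representation is irreducible. If $\dim V_1=2$, its proper subrepresentations are totally isotropic. By assumption $V_{\mathrm{alg}}$ is not totally isotropic, so it equals $V_1$.
\end{proof}

\section{The Tate conjecture for powers}\label{S6}

\subsection{Generators of the cohomology ring}

We recall some results of Markman. For a possibly twisted perfect complex $\mathcal F$ of nonzero rank, put
$\kappa(\mathcal F)=\ch(\mathcal F)\exp(-c_1(\mathcal F)/\operatorname{rk}\mathcal F)$.

\begin{thm}[{\cite{MarkmanGen,MarkmanBB}; see also \cite{CM}}]\label{kappa}
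Let $n\ge2$. There is a smooth projective moduli space $\mathcal M$ of dimension $2n$, parametrizing stable sheaves on a complex projective $K3$ surface $S$, with the following properties. Let $\mathcal E$ be a possibly twisted universal sheaf. Its Chern character is defined up to the exponential of a class in $H^2(\mathcal M,\Q)$. On $\mathcal M\times\mathcal M$, put
\[
\mathcal F=Rp_{13*}R\mathcal{H}om(p_{12}^*\mathcal E,p_{23}^*\mathcal E),
\]
where the $p_{ab}$ are the projections from $\mathcal M\times S\times\mathcal M$.
\begin{enumerate}
\item The K\"unneth factors of $\ch(\mathcal E)$ generate the ring $H^*(\mathcal M,\Q)$.
\item For every complex projective variety $X$ of $K3^{[n]}$-type, there is a parallel transport isomorphism $H^*(\mathcal M,\Q)\cong H^*(X,\Q)$ which, applied to both factors, takes $\kappa(\mathcal F)$ to an algebraic class on $X\times X$.
\end{enumerate}
\end{thm}

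The next argument is a variant of that of Charles and Markman \cite{CM}.

\begin{prop}\label{generators}
There exist algebraic classes $c_j\in H^{2j}(Y_\Fb,\Q_\ell(j))$ and algebraic maps $u_j\colon H\to H^{2j}(Y_\Fb,\Q_\ell(j))$, for $j\geq1$, such that the $c_j$ and the images of the $u_j$ generate the cohomology ring. There is also a non-degenerate algebraic tensor $\omega\in H\otimes H$.
\end{prop}

\begin{proof}
The K\"unneth projectors are algebraic over $\Fb$ by \cite{KM}. For a $K3$ surface or a cubic fourfold, take the powers of $h$, the identity of $H$, and the middle K\"unneth component of the diagonal.

Let $Y$ be of $K3^{[n]}$-type with $n\ge2$. Let $v_0$ be the Mukai vector of the sheaves parametrized by $\mathcal M$. It has square $2n-2\ne0$. Complete it to an orthogonal basis $v_0,\dots,v_{23}$ of $H^*(S,\Q)$ for the Mukai pairing. Write
\[
\ch(\mathcal E)\sqrt{\mathrm{td}_S}=\sum_{a=0}^{23}v_a\otimes e^a,
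\qquad e^a=\sum_je^a_j,\quad e^a_j\in H^{2j}(\mathcal M,\Q).
\]
We have $e^0_0=1$, and $e^a_0=0$ for $a\geq1$. We normalize $\ch(\mathcal E)$ so that $e_1^0=0$. The classes $e^1_1,\dots,e^{23}_1$ form a basis of $H^2(\mathcal M,\Q)$, since they span it and $b_2(\mathcal M)=23$. The Grothendieck--Riemann--Roch theorem gives
\[
\kappa(\mathcal F)=-\sum_{a=0}^{23}\langle v_a,v_a\rangle\,(e^a)^\vee\otimes e^a,
\]
where $\vee$ acts as $(-1)^j$ on $H^{2j}$. No exponential factor appears, because the right-hand side has no term of degree $2$. The components of bidegrees $(0,2j)$ and $(2,2j)$ are
\[
-\langle v_0,v_0\rangle\,1\otimes e^0_j
\qquad\text{and}\qquad
\sum_{a\ge1}\langle v_a,v_a\rangle\,e^a_1\otimes e^a_j .
\]
Viewed as maps from $H^{4n}$ and $H^{4n-2}$ to $H^{2j}$, they have images which together contain all the $e^a_j$. By Theorem \ref{kappa} (1), these images generate the ring. The component of bidegree $(2,2)$ is non-degenerate.

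These properties are preserved by parallel transport and by specialization. By Theorem \ref{kappa} (2), they hold for an algebraic class on $Y_\Fb\times Y_\Fb$. Let $\omega$ be its component of bidegree $(2,2)$. Let $c_j$ be the image of $h^{2n}$ under the component of bidegree $(0,2j)$. Let $u_j$ be the Lefschetz isomorphism $H^2\cong H^{4n-2}$ followed by the component of bidegree $(2,2j)$.
\end{proof}

\subsection{Tate classes in tensor powers}

\begin{lem}\label{tensors}
Assume that $V_1$ is algebraic. Then the Frobenius invariants in $H^{\otimes k}$ are algebraic for $k\le2$. If $Y$ is neat, they are algebraic for every $k$.
\end{lem}

\begin{proof}
Put $H_1=\Q_\ell h^i\oplus V_1$. The case $k\le1$ holds by assumption. The invariants in $H\otimes H$ are the sum of $H_1\otimes H_1$ and the invariants in $T\otimes T$. The component $\omega_T\in T\otimes T$ of $\omega$ is algebraic, invariant and non-degenerate. Hence every invariant in $T\otimes T$ has the form $(z\otimes1)\omega_T$ with $z\in\End_{\Frob_q}(T)$. It is algebraic by Theorem \ref{End}.

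In general, the invariants in $H^{\otimes k}$ are spanned by tensor products of eigenvectors whose eigenvalues have product $1$. If $Y$ is neat, each eigenvalue $\alpha\ne1$ occurs in such a product as often as $\alpha^{-1}$. After a permutation of the factors, the tensor is then a product of invariants in $H$ and in $H\otimes H$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{proofB}

(1) If the geometric Picard number is at least $2$, there is a nonzero primitive divisor class with rational coefficients. By the Hodge index theorem, it has nonzero pairing with itself. Proposition \ref{invariant} shows that $V_1$ is algebraic, and (D) follows from Lemma \ref{change}.

(2), (3) By (D), the space $V_1$ is algebraic. By Proposition \ref{generators} and the K\"unneth formula, $H^{2j}(Y^m_\Fb,\Q_\ell(j))$ is the sum of the images of finitely many maps
\[
H^{\otimes k}\to H^{2j}(Y^m_\Fb,\Q_\ell(j)),\qquad
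y_1\otimes\dots\otimes y_k\mapsto c\cdot\prod_{\nu=1}^k\mathrm{pr}_{a_\nu}^*u_{j_\nu}(y_\nu),
\]
where $c$ is an algebraic class. These maps are algebraic, and they commute with Frobenius after a finite extension of $\F_q$. Since each $j_\nu$ is at least $1$, we have $k\le j$.

Frobenius is semisimple on each $H^{\otimes k}$, and none of its eigenvalues is a nontrivial root of unity. So the part of the target on which the eigenvalues are roots of unity is spanned by the images of invariants. By Lemma \ref{tensors}, this part is algebraic if $j\le2$, and for every $j$ if $Y$ is neat. We conclude by Lemma \ref{change}. \qed

\subsection{Proof of Theorem \ref{C}}\label{proofC}

We apply the preceding results to $Y=X$. If $p$ is odd, then $V_1$ is algebraic by the Tate conjecture in codimension $2$ for cubic fourfolds, due to Madapusi Pera \cite{MP} (and to Charles \cite{Charles} for $p\geq5$). Under the other assumption, the primitive part of the class of the surface is not numerically trivial. It therefore pairs nontrivially with a primitive algebraic class, and $V_1$ is algebraic by Proposition \ref{invariant}.

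The cohomology of $X$ is spanned by $H$ and the powers of $h$. Hence the cohomology of $X^m$ is a sum of spaces $H^{\otimes k}$ with $k\le m$, multiplied by algebraic classes. The assertions on powers of $X$ follow from Lemmas \ref{tensors} and \ref{change}.

The scheme of lines on a lifting of $X$ is smooth and projective over $\O_K$; see \cite{AK}. So $F(X)$ is of $K3^{[2]}$-type. By \cite{BD} and specialization, the incidence correspondence gives an algebraic isomorphism from $H$ to $H^2(F(X)_\Fb,\Q_\ell(1))$. Thus $F(X)$ satisfies (D) by Lemma \ref{change}, and Theorem \ref{B} (2) applies. \qed

\begin{rem}\label{ordinary}
Fix a $p$-adic valuation on $\overline\Q$. Suppose that, ignoring multiplicities, only one eigenvalue $\alpha_0$ on $T$ has negative valuation. This is so in the ordinary case. Then $Y$ is neat, by the following argument of Zarhin \cite{ZarhinK3}. Each $\alpha_\nu$ is integral away from $p$, has absolute value $1$ at all infinite places, and is not a root of unity. By Kronecker's theorem, some conjugate $\tau(\alpha_\nu)$ has negative valuation, so it equals $\alpha_0$. Apply $\tau$ to a relation $\prod_\lambda\alpha_\lambda^{m_\lambda}=1$. The only eigenvalues of nonzero valuation are $\alpha_0^{\pm1}$, and hence $m_\nu=0$.
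\end{rem}

\begin{rem}\label{K3}
We explain how the known theorems for $K3$ surfaces follow. A $K3$ surface $X$ over $\F_q$ has a projective lifting over a finite extension of the Witt ring of $\Fb$ \cite{DeligneLift}. The closure of the corresponding point of the Hilbert scheme over $\Z_p$ is flat. A quasi-section of it gives a lifting over some $\O_K$.

The Hilbert scheme $X^{[2]}$ is then of $K3^{[2]}$-type, and has Picard number at least $2$. It satisfies (D) by Theorem \ref{B} (1). The blow-up of the diagonal of $X\times X$ exhibits $H^2(X)$ as a direct summand of $H^2(X^{[2]})$ through algebraic maps. Hence $X$ satisfies (D), and Theorem \ref{B} (2) gives the Tate conjecture for $X\times X$. This proof is the same in every characteristic, including $2$.
\end{rem}

\end{document}
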